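# Global smooth solutions with large initial data for three-dimensional heat-conducting gases with mass diffusion or capillarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we prove that three models of a viscous, heat-conducting ideal gas have unique global smooth solutions in three dimensions, for initial data of any size and without symmetry. The first is the Brenner–Navier–Stokes–Fourier system with constant Newtonian viscosities $\lambda<7\mu$, an arbitrarily small constant mass diffusivity, and heat conductivity $\kappa\gtrsim(1+\theta)^b$, $b>1$. The second is Svärd's alternative Navier–Stokes system. Both are treated in bounded domains. The third is the periodic non-isothermal Navier–Stokes–Korteweg system with quantum capillarity, for which we cover the whole energy-subcritical range $b>1/2$. We build on the density estimates developed for barotropic Korteweg fluids by Huang–Meng–Zhang and Huang–Gu–Lei. The new step is to close these estimates together with those for the temperature, before any pointwise bound on the density is known.

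## 1 Introduction

This paper deals with the regularity problem for viscous, heat-conducting gases in three dimensions. We begin with the two-velocity system
$$
\begin{cases}
\rho_t+\operatorname{div}(\rho u)=0,\qquad u=v-\nu(\rho)\nabla\log\rho,\\
\rho(v_t+u\cdot\nabla v)+\nabla(\rho\theta)=\operatorname{div}\mathbb S,\\
c_v\rho(\theta_t+u\cdot\nabla\theta)-\operatorname{div}(\kappa\nabla\theta)=\mathbb S:\nabla v-\rho\theta\operatorname{div}v .
\end{cases}\tag{1.1}
$$
Here $\rho$ is the density, $\theta$ the temperature, $u$ the mass velocity and $v$ the volume velocity. The gas constant is normalized to one, $c_v>0$ is a constant, and $\kappa=\kappa(\rho,\theta)$ is the heat conductivity. We write $\mathcal D(v)$ for the symmetric part of $\nabla v$ and consider two constitutive laws.

**(B)** Brenner's model [2] with constant coefficients $\nu>0$, $\mu$, $\lambda$:
$$\mathbb S=2\mu\mathcal D(v)+\lambda(\operatorname{div}v)\mathbb I.$$
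Setting $\nu=0$ would give the classical Navier–Stokes–Fourier system.

**(S)** Svärd's model [25], with constants $\mu_0,\mu_1,\kappa_r>0$:
$$\nu=\frac{\mu_0}{\rho}+\mu_1\rho,\qquad \mathbb S=\rho\nu\nabla v,\qquad \kappa=c_v\rho\nu+4\kappa_r\theta^3.$$
In conservative form, this is the full Euler system with the diffusion $\operatorname{div}(\nu\nabla\,\cdot)$ acting on each conserved quantity and with $\kappa_r\Delta\theta^4$ added to the energy equation.

Our third model, denoted **(K)**, is the heat-conducting Korteweg system of Dunn–Serrin [7] with viscosity $\rho$ and capillarity $1/\rho$:
$$
\begin{cases}
\rho_t+\operatorname{div}(\rho u)=0,\\
\rho(u_t+u\cdot\nabla u)+\nabla(\rho\theta)=\operatorname{div}(2\rho\mathcal D(u))+\operatorname{div}(\rho\nabla^2\log\rho),\\
c_v\rho(\theta_t+u\cdot\nabla\theta)-\operatorname{div}(\kappa\nabla\theta)=2\rho|\mathcal D(u)|^2-\rho\theta\operatorname{div}u .
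\end{cases}\tag{1.2}
$$

We first recall what is known about (1.1). Feireisl–Vasseur [9] constructed global weak solutions of Brenner's model with constant mass diffusivity. Svärd [25] adapted their estimates to construct weak entropy solutions of (S). Global classical solutions of Brenner's system with large data were recently obtained by Eo–Eun–Kang [8] in one space dimension.

For barotropic Korteweg fluids, the effective velocity of Bresch–Desjardins [3] and Jüngel [18] makes the mass equation parabolic. Haspot [13] used this structure to study strong solutions. Huang–Meng–Zhang [17] proved global regularity for large periodic data by bounding the effective velocity in terms of $(\log\|\rho^{-1}\|_{L^\infty})^{1/2}$. Huang–Gu–Lei [16], whose paper is our starting point, solved the Cauchy problem. Later work treats other coefficients [11], far-field vacuum [10] and bounded domains [21]. In all these results the pressure is a function of the density.

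Much less is known when the temperature is an unknown. For non-isothermal Korteweg systems in several dimensions there are local and small-data results [12, 15]. Large smooth solutions were obtained by Chen–He–Zhao [4] in one dimension. Without capillarity, Lei–Song [20] obtained large strong solutions in two dimensions for a class of variable transport coefficients.

To our knowledge, it has remained open for each of (B), (S) and (K) whether large smooth solutions stay smooth in three dimensions. We show that they do, under the growth condition
$$
\kappa\in C^\infty((0,\infty)\times[0,\infty)),\qquad \kappa(\rho,\theta)\ge\kappa_0(1+\theta)^b,\qquad\kappa_0>0.\tag{1.3}
$$
No upper bound on $\kappa$ is imposed. For (S), condition (1.3) holds with $b=3$.

The domain $\Omega$ is either $\mathbb T^3$ or a smooth bounded domain of $\mathbb R^3$. In the latter case we prescribe
$$
v=0,\qquad \partial_n\rho=\partial_n\theta=0\qquad\text{on }\partial\Omega.\tag{1.4}
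$$
Let $Q_T=(0,T)\times\Omega$, and let $W^{2,1}_6(Q_T)$ be the space of functions $f$ with $f,f_t,\nabla f,\nabla^2f\in L^6(Q_T)$.

**Theorem 1.1.** *Consider either (S), or (B) with*
$$\mu>0,\qquad -\tfrac23\mu\le\lambda<7\mu,\qquad \text{(1.3) for some } b>1 .$$
*Let $(\rho_0,v_0,\theta_0)\in W^{2,6}(\Omega)$ satisfy (1.4), with $\rho_0,\theta_0>0$ on $\overline\Omega$. Then (1.1), (1.4) has a unique global solution with these data such that, for every $T<\infty$,*
$$(\rho,v,\theta)\in W^{2,1}_6(Q_T),\qquad C(T)^{-1}\le\rho,\theta\le C(T)\quad\text{in }Q_T.$$
*The solution belongs to $C^\infty((0,\infty)\times\overline\Omega)$.*

**Theorem 1.2.** *Let $\Omega=\mathbb T^3$, and let $\kappa\in C^\infty((0,\infty)^2)$ satisfy $\kappa\ge\kappa_0\theta^b$ for some $\kappa_0>0$ and $b>1/2$. Let $\rho_0\in W^{3,6}$ and $u_0,\theta_0\in W^{2,6}$, with $\rho_0,\theta_0>0$. Then (1.2) has a unique global solution with these data such that, for every $T<\infty$,*
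$$(\rho,\nabla\rho,u,\theta)\in W^{2,1}_6(Q_T),\qquad C(T)^{-1}\le\rho,\theta\le C(T)\quad\text{in }Q_T.$$
*The solution belongs to $C^\infty((0,\infty)\times\mathbb T^3)$.*

**Remark 1.1.** In (B), the diffusivity $\nu$ may be arbitrarily small and is unrelated to the viscosities. The Stokes relation $\lambda=-2\mu/3$ and the radiative law $\kappa=1+\theta^3$ are allowed.

**Remark 1.2.** For $\kappa=\kappa_0\theta^b$, system (1.2) on $\mathbb R^3$ is invariant under
$$(\rho,u,\theta)\mapsto(\ell^{2b}\rho,\ell u,\ell^2\theta)(\ell^2t,\ell x),$$
which multiplies the energy by $\ell^{2b-1}$. Thus $b>1/2$ is exactly the energy-subcritical range. It contains the Chapman–Enskog conductivity exponents $b=\frac12+\frac2a$ of the inverse-power potentials $r^{-a}$.

**Remark 1.3.** We do not treat $b\le1$ in (B), $b\le1/2$ in (K), or Brenner's variable diffusivity $\nu=\kappa/(c_p\rho)$. The bounds are not uniform as $\nu\to0$.

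For (K), we set $z=\nabla\log\rho$ and $v=u+z$. With $D_t=\partial_t+u\cdot\nabla$, differentiating the mass equation gives $\rho D_tz_i=-\partial_j(\rho\,\partial_iu_j)$. Since $\nabla z$ is symmetric, we obtain
$$
\begin{cases}
\rho_t-\Delta\rho=-\operatorname{div}(\rho v),\\
\rho D_tv_i-\operatorname{div}(\rho\nabla v_i)=-\partial_i(\rho\theta),\\
\rho D_tz_i-\operatorname{div}(\rho\nabla z_i)=-\partial_j(\rho\,\partial_iv_j).
\end{cases}\tag{1.5}
$$
Hence in all three models the density solves a parabolic equation with drift $v$. We now describe how this is used.

**Upper bound of $\rho$.** As in [13, 16, 17], the aim is to bound $\int\rho|v|^p$ for some $p>3$. This now requires information on the temperature, whose source is quadratic in the velocity gradient.

For (B), we show that $\int\rho|v|^p$ grows sublinearly in $\sup\rho$, while $\sup\rho$ grows at most linearly in $\int\rho|v|^p$. For (K), we estimate the fourth moment of $(v,z)$, the maximum of $\rho$ and the weighted $H^1$ norm of $(v,z)$ by powers of the single quantity $Z=1+\|1+\theta\|^2_{L^2H^1}$. The temperature equation then gives
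$$Z\le CZ^{2(1-b)},$$
which closes when $b>1/2$.

**Lower bound of $\rho$.** In (B) and (S) the viscosity does not degenerate. The preceding step therefore puts $v$ in a subcritical Serrin class, and Moser iteration applies. In (K) the viscosity vanishes at vacuum. We first bound $\theta$ pointwise without using $\inf\rho$, by means of a Calderón–Zygmund estimate with small powers of $\rho$ as weights. The logarithmic inequality of [16, 17] then becomes available.

Section 2 collects the linear and local theory. Sections 3 and 4 contain the density bounds. Section 5 gives the high-order estimates, and Section 6 concludes the proofs.

## 2 Preliminaries

We write $\int$ for integration over $\Omega$, $\iint$ for integration over $Q_T$, and $\sup$ for the supremum over $0\le t\le T$. The norm of $L^r(\Omega)$ is $\|\cdot\|_r$. The symbols $L^r$ and $L^sL^r$ refer to $L^r(Q_T)$ and $L^s(0,T;L^r(\Omega))$.

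In the estimates, $0<T<T^*<\infty$. Constants may depend on the data, the coefficients, $\Omega$, $T^*$ and fixed exponents, but **never on $T$**.

### 2.1 Linear and local theory

We use the following classical results.

**Lemma 2.1.** *Let $f$ be smooth on $[0,T^*)\times\overline\Omega$. The constants below may depend on $f(0)$.*

*(i) The periodic, Dirichlet and Neumann heat semigroups satisfy*
$$\|e^{t\Delta}\operatorname{div}F\|_s+\|\nabla e^{t\Delta}F\|_s\le Ct^{-\frac12-\frac32(\frac1r-\frac1s)}\|F\|_r,\qquad 1<r\le s\le\infty,$$
*for bounded $t>0$, where $F\cdot n=0$ for the first term in the Neumann case. By Young's inequality in time, the corresponding Duhamel integrals map $L^r$ to $L^s$ whenever $\frac1r-\frac1s<\frac15$.*

*(ii) Suppose that*
$$f_t-\operatorname{div}(a\nabla f)=\operatorname{div}F+g,\tag{2.1}$$
*where $a$ is a scalar with $C^{-1}\le a\le C$, under periodic or no-flux conditions. If $|f|\le C$ and $F,g$ are bounded in $L^r$ for some $r>5$, then $f$ is bounded in a Hölder space on $\overline{Q_T}$.*

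*(iii) In (2.1), let $a$ be bounded and uniformly continuous on $Q_{T^*}$. Assume that it is either a scalar as in (ii), or a uniformly positive definite tensor with periodic or Dirichlet conditions. Then*
$$\|\nabla f\|_{L^r}\le C(1+\|F\|_{L^r}+\|g\|_{L^r}),\qquad 2\le r<\infty .$$

*(iv) Let $a$ be a uniformly continuous scalar with $C^{-1}\le a\le C$. Let $\mathcal A$ be the periodic, Dirichlet or Neumann Laplacian, or the periodic or Dirichlet operator $\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$. If $f$ satisfies the boundary condition, then*
$$\|f\|_{W^{2,1}_6(Q_T)}\le C(1+\|f_t-a\mathcal Af\|_{L^6}).$$

For (i), see [19, Ch. IV] and [26, Lemma 1.3]. Part (ii) is the De Giorgi–Nash theorem [19, Ch. III], [22, Ch. VI]. For (iii) see [6], and for (iv) see [5].

We put $U=(\rho,v,\theta)$ for (B) and (S), and $U=(\log\rho,v,z,\theta)$ for (K). Until Section 6 we assume (1.3) for (K) as well.

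**Lemma 2.2.** *For the data of Theorems 1.1 and 1.2, there is a unique maximal solution on an interval $[0,T^*)$, $0<T^*\le\infty$, with $\rho>0$ and $U\in W^{2,1}_6(Q_T)$ for all $T<T^*$. It is smooth for $t>0$, and $\theta>0$. If $T^*<\infty$, the properties $\inf_{Q_{T^*}}\rho>0$ and $U\in W^{2,1}_6(Q_{T^*})$ cannot both hold.*

*Proof.* Extend $\kappa$ smoothly and positively to $\theta<0$. Each system takes the form
$$U_t-\mathcal A(U)\nabla^2U=G(U,\nabla U)\tag{2.2}$$
with smooth $\mathcal A$ and $G$. For (B) and (S), the principal part is block diagonal, with blocks as in Lemma 2.1(iv).

For (K), we treat $\sigma=\log\rho$ and $z$ as independent unknowns satisfying
$$
\sigma_t-\Delta\sigma=|z|^2-v\cdot z-\operatorname{div}v,\qquad z_t-\Delta z+\nabla\operatorname{div}v=\nabla(|z|^2-v\cdot z).\tag{2.3}
$$
The principal part is then triangular. The difference $z-\nabla\sigma$ solves the heat equation with zero data, so it vanishes.

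In each case the linearized principal part has maximal $L^6$ regularity [5], and the trace space $W^{5/3,6}$ embeds into $C^{1}(\overline\Omega)$. The local existence theorem for quasilinear parabolic equations [23, Theorem 5.1.1] gives a unique solution for any datum in the trace space with positive density that satisfies the boundary conditions. Schauder estimates [19] give smoothness for $t>0$. The viscous heating is nonnegative, so the minimum principle gives $\theta>0$.

If both of the stated properties hold, then $U(t)$ has a limit in the trace space as $t\to T^*$, with positive density. The solution can then be continued. ∎

In Sections 3–5 we suppose that $T^*<\infty$. After moving the time origin slightly, we may assume that the solution is smooth on $[0,T^*)\times\overline\Omega$.

### 2.2 An iteration lemma

We need Moser's iteration in the form of Alikakos [1], keeping track of the starting exponent as in [16, 17].

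**Lemma 2.3.** *Let $\phi\ge0$ and $0<\omega\le C$ be continuous on $\overline{Q_T}$, and put*
$$N_k=\max\Big\{1+\|\phi(0)\|_\infty,\ \Big(\iint\omega\phi^k\Big)^{1/k}\Big\}.$$
*Let $1\le s<5/3$, $V\ge1$ and $k_0\ge2$. Suppose that*
$$\sup\int\omega\phi^k+\int_0^T\|\phi^{k/2}\|_6^2\,dt\le C_1Vk^{C_1}N_{sk}^k\qquad\text{for all }k\ge k_0 .\tag{2.4}$$
*Then $\|\phi\|_{L^\infty}\le CV^{C/k_0}N_{sk_0}$, with $C$ independent of $V$ and $k_0$.*

*Proof.* Hölder's inequality gives
$$\iint\omega\phi^{5k/3}\le C\Big(\sup\int\omega\phi^k\Big)^{2/3}\int_0^T\|\phi^{k/2}\|_6^2\,dt.$$
Hence $N_{5k/3}\le(CVk^{C_1})^{1/k}N_{sk}$. Iterate along $k_j=(\frac5{3s})^jk_0$, and use $\sum k_j^{-1}\le C/k_0$ and $\sum k_j^{-1}\log k_j\le C$. ∎

## 3 A priori estimates: Upper bound of $\rho$

Put $\Theta=1+\theta$. Let $w=v$ for (B) and (S), and $w=(v,z)$ for (K). In all cases the temperature equation reads
$$c_v\rho D_t\theta-\operatorname{div}(\kappa\nabla\theta)=H:=\mathcal Q-\rho\theta d,\qquad \mathcal Q\ge0.$$
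Here $(\mathcal Q,d)=(\mathbb S:\nabla v,\operatorname{div}v)$ for (B) and (S), and $(\mathcal Q,d)=(2\rho|\mathcal D(u)|^2,\operatorname{div}u)$ for (K).

Since $u\cdot n=0$ on the boundary, $\frac d{dt}\int\rho f=\int\rho D_tf$ for smooth $f$. In particular, for $k>0$,
$$\frac{c_v}k\frac d{dt}\int\rho\Theta^k+(k-1)\int\kappa\Theta^{k-2}|\nabla\theta|^2=\int H\Theta^{k-1}.\tag{3.1}$$
Condition (1.3) remains true when $b$ is decreased. We may therefore assume that $1<b<2$ in (B) and $\frac12<b<1$ in (K).

### 3.1 Estimates common to the three models

**Proposition 3.1.** *The mass $m_0=\int\rho$ is constant, and*
$$\sup\int\rho(|w|^2+\Theta)+\sup\|\rho\|_r\le C.\tag{3.2}$$
*Here $r$ is any number in $[2,3)$ for (B), $r=2$ for (S), and $r=3$ for (K).*

*Proof.* The conserved energy is $\int\rho(\frac12|v|^2+c_v\theta)$ for (1.1) and $\int\rho(\frac12|u|^2+\frac12|z|^2+c_v\theta)$ for (1.2). This bounds the first term.

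For (K), it also bounds $\sqrt\rho$ in $H^1$, and hence $\rho$ in $L^3(\Omega)$.

For (S), we have $\nu\ge\mu_1\rho$, so
$$\frac12\frac d{dt}\int\rho^2\le-\mu_1\int\rho|\nabla\rho|^2+\int\rho v\cdot\nabla\rho\le C\int\rho|v|^2\le C.$$

For (B), we use
$$\rho(t)=e^{\nu t\Delta}\rho_0-\int_0^te^{\nu(t-\tau)\Delta}\operatorname{div}(\rho v)(\tau)\,d\tau\tag{3.3}$$
and $\|\rho v\|_{2r/(r+1)}\le\|\rho\|_r^{1/2}\|\sqrt\rho v\|_2$. The time singularity in Lemma 2.1(i) has exponent $\frac12+\frac34(1-\frac1r)$, which is less than one for $r<3$. Thus $\sup\|\rho\|_r\le C+C\sup\|\rho\|_r^{1/2}$, and the claim follows. ∎

The next two lemmas follow arguments used in [9, 25].

**Lemma 3.1.** *For $\alpha>0$ and $f\ge0$, uniformly in time,*
$$\|f\|_6\le C\|f\|_{H^1}\le C\|\nabla f\|_2+C_\alpha\Big(\int\rho f^\alpha\Big)^{1/\alpha}.\tag{3.4}$$

*Proof.* By Chebyshev's inequality, the set $E=\{f^\alpha\le2m_0^{-1}\int\rho f^\alpha\}$ carries at least half of the mass. Since $\|\rho\|_2\le C$, it follows that $|E|\ge c>0$. The mean $\bar f$ satisfies $\bar f|E|^{1/2}\le\|f-\bar f\|_2+\|f\|_{L^2(E)}$. The Poincaré and Sobolev inequalities finish the proof. ∎

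**Lemma 3.2.** *For $b<\beta<1+b$,*
$$Y_\beta:=\int_0^T\|\Theta\|_{3\beta}^\beta\,dt\le C+C\iint\rho\theta|d|.\tag{3.5}$$

*Proof.* Take $k=\beta-b\in(0,1)$ in (3.1). We have $\mathcal Q\ge0$, $\Theta^{k-1}\le1$ and $\int\rho\Theta^k\le C$. Therefore
$$(1-k)\iint\kappa\Theta^{k-2}|\nabla\theta|^2\le C+\iint\rho\theta|d|.$$
By (1.3), the left side controls $\iint|\nabla\Theta^{\beta/2}|^2$. Now apply (3.4) with $f=\Theta^{\beta/2}$ and $\alpha=2/\beta$. ∎

### 3.2 The models of Brenner and Svärd

**Proposition 3.2.** *For (B) and (S), there are $p>3$ and $\beta>2$ such that*
$$\sup\int\rho|v|^p+\|v\|_{L^pL^{3p}}+\|\Theta\|_{L^\beta L^{3\beta}}\le C.\tag{3.6}$$

*Proof.* **Case 1: model (B).** Fix $\beta\in(2,1+b)$. Testing the momentum equation with $v$ gives
$$\iint|\nabla v|^2\le C+C\iint\rho^2\theta^2.$$
Define $r_0$ by $\frac1{r_0}=\frac12-\frac1{3\beta}$, so that $2<r_0<3$. By (3.2) and (3.5),
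$$Y_\beta\le C+C\iint\rho^2\theta^2\le C+C\sup\|\rho\|_{r_0}^2\int_0^T\|\Theta\|_{3\beta}^2\,dt\le C+CY_\beta^{2/\beta}.$$
Hence $Y_\beta\le C$.

Since $\lambda<7\mu$ and $\beta>2$, we can choose $p>3$ so close to $3$ that
$$(p-2)^2(\mu+\lambda)<4(p-1)\mu,\qquad p-3+\tfrac2\beta<1.\tag{3.7}$$
We test the momentum equation with $|v|^{p-2}v$, as in Hoff [14] and Sun–Wang–Zhang [24]; see also [9]. Recall that $\operatorname{div}\mathbb S=\mu\Delta v+(\mu+\lambda)\nabla\operatorname{div}v$ with $\mu+\lambda>0$. Put $\xi=|\nabla|v||\le|\nabla v|$. After integration by parts, the viscous integrand is at least $|v|^{p-2}$ times
$$
\begin{aligned}
&\mu|\nabla v|^2+\mu(p-2)\xi^2+(\mu+\lambda)\big(|\operatorname{div}v|^2-(p-2)\xi|\operatorname{div}v|\big)\\
&\qquad\ge\mu|\nabla v|^2+\Big(\mu(p-2)-\tfrac14(\mu+\lambda)(p-2)^2\Big)\xi^2\ \ge\ c|\nabla v|^2 .
\end{aligned}
$$
Applying Young's inequality to the pressure term, we find
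$$\frac d{dt}\int\rho|v|^p+c\int|v|^{p-2}|\nabla v|^2\le C\int\rho^2\theta^2|v|^{p-2}.\tag{3.8}$$

Let $A=1+\|\rho\|_{L^\infty}$, and define
$$\frac1l=1-\frac2{3\beta}-\frac{p-2}2,\qquad a=3-\frac p2-\frac rl .$$
By (3.7), $1/l>0$. As $r\uparrow3$, the number $a$ tends to $p-3+\frac2\beta\in(0,1)$. We fix $r<3$ for which $0<a<1$. Hölder's inequality and (3.2) give
$$
\int\rho^2\theta^2|v|^{p-2}\le\|\theta\|_{3\beta}^2\Big(\int\rho|v|^2\Big)^{\frac{p-2}2}\|\rho^{3-\frac p2}\|_l
\le C\|\theta\|_{3\beta}^2A^a\|\rho\|_r^{r/l}.
$$
Integrating (3.8), we obtain
$$\sup\int\rho|v|^p+\iint\big|\nabla|v|^{p/2}\big|^2\le CA^a.\tag{3.9}$$
On the other hand, since $p>3$, formula (3.3) and Lemma 2.1(i) yield
$$A\le C+C\sup\|\rho v\|_p\le C+CA^{1-\frac1p}A^{\frac ap}.$$
Thus $A\le C$. Now (3.9) and (3.4) imply (3.6).

**Case 2: model (S).** Here $\rho\nu=\mu_0+\mu_1\rho^2$. For $p\ge2$, testing with $|v|^{p-2}v$ gives
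$$\frac d{dt}\int\rho|v|^p+c\int(1+\rho^2)|v|^{p-2}|\nabla v|^2\le C\int\theta^2|v|^{p-2}.\tag{3.10}$$
Take $\beta=7/2$. From (3.10) with $p=2$ and (3.5), we get
$$Y_\beta\le C+C\iint\theta^2\le C+CY_\beta^{4/7}.$$
Hence $Y_\beta\le C$, as was already found in [25].

Now take $p=7/2$. The right side of (3.10) is at most $\varepsilon\|v\|_{3p}^p+C_\varepsilon\|\theta\|_{3p}^p$. By (3.4) with $\alpha=4/p$,
$$\|v\|_{3p}^p\le C\big\|\nabla|v|^{p/2}\big\|_2^2+C.$$
Choosing $\varepsilon$ small and integrating in time proves (3.6). ∎

For (S), the upper bound of $\rho$ will be deduced from (3.6) together with the lower bound, in Proposition 4.1.

### 3.3 The Korteweg system

For $m\ge2$ and $0<\alpha\le1$, set
$$\mathcal M_{m,\alpha}=\sup\int\rho^\alpha|w|^m+\iint\rho^\alpha|w|^{m-2}|\nabla w|^2,\qquad h=\sqrt\rho\,|\nabla w|.$$
Note that
$$|H|\le C\rho(|\nabla w|^2+\theta|\nabla w|)\le C(h^2+\rho\theta^2).\tag{3.11}$$

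**Lemma 3.3.** *For (K),*
$$\mathcal M_{m,\alpha}\le C+C\iint\rho^\alpha|w|^{m-2}\big(\theta^2+(1-\alpha)|w|^4\big).\tag{3.12}$$
*In particular,*
$$\mathcal M_{m,1}+\iint\rho\theta^2|w|^{m-2}\le C\Big(1+\int_0^T\|\rho^{1/m}\theta\|_m^2\,dt\Big)^{m/2}.\tag{3.13}$$

*Proof.* Let $\Lambda=2(m-1)$ and $W=(\Lambda v,z)$. By (1.5),
$$\rho D_tW-\operatorname{div}(\rho\nabla W)=-\operatorname{div}(\rho\mathbb F),\qquad|\mathbb F|\le C\theta+\Lambda^{-1}|\nabla W|.$$
Test this equation with $\rho^{\alpha-1}|W|^{m-2}W$. We use the inequalities
$$\nabla W:\nabla(|W|^{m-2}W)\ge|W|^{m-2}|\nabla W|^2,\qquad|\nabla(|W|^{m-2}W)|\le(m-1)|W|^{m-2}|\nabla W|,$$
and the identities $D_t\rho^{\alpha-1}=(1-\alpha)\rho^{\alpha-1}\operatorname{div}u$ and $\nabla\rho^{\alpha-1}=(\alpha-1)\rho^{\alpha-1}z$. The result is
$$
\begin{aligned}
&\frac1m\frac d{dt}\int\rho^\alpha|W|^m+\frac12\int\rho^\alpha|W|^{m-2}|\nabla W|^2\\
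&\qquad\le C\int\rho^\alpha\theta|W|^{m-2}|\nabla W|+C(1-\alpha)\int\rho^\alpha|W|^m(|\nabla W|+\theta).
\end{aligned}
$$
Young's inequality gives (3.12). For (3.13), use
$$\int\rho\theta^2|w|^{m-2}\le\|\rho^{1/m}\theta\|_m^2\,\mathcal M_{m,1}^{1-2/m}$$
and Young's inequality once more. ∎

**Lemma 3.4.** *For (K), $\iint(h^2+\rho\Theta^2)\le C$.*

*Proof.* For $s\ge1$, Hölder's inequality and (3.2) give
$$\int\rho\Theta^{s+\frac12}\le\|\rho\Theta\|_1^{1/2}\|\rho\|_3^{1/2}\|\Theta\|_{3s}^s\le C\|\Theta\|_{3s}^s.\tag{3.14}$$
By (3.12) with $m=2$ and $\alpha=1$, we have $\iint h^2\le C+C\iint\rho\Theta^2$. Fix $\beta\in(\frac32,1+b)$. Using (3.5), and then (3.14) with $s=3/2$, we find
$$Y_\beta\le C+C\iint\rho\Theta^2\le C+CY_\beta^{3/(2\beta)}.$$
Since $3/(2\beta)<1$, all these quantities are bounded. ∎

The following proposition is the central estimate for (K).

**Proposition 3.3.** *For (K),*
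$$\|\rho\|_{L^\infty}+\|\Theta\|_{L^2H^1}+\|h\|_{L^{10/3}}\le C.$$

*Proof.* Let $Z=1+\int_0^T\|\Theta\|_{H^1}^2dt$.

**Step 1: The fourth moment and the density.** We have $\|\rho^{1/4}\theta\|_4\le\|\rho\|_3^{1/4}\|\theta\|_6$. Hence (3.13) gives
$$\sup\int\rho|w|^4+\iint\rho|w|^2(|\nabla w|^2+\theta^2)\le CZ^2.\tag{3.15}$$
Apply the Gagliardo–Nirenberg inequality $\|f\|_\infty\le C\|f\|_{12}^{1/2}\|f\|_{W^{1,4}}^{1/2}$ to $f=\rho^{1/4}$. Since $\|\rho\|_3\le C$, we obtain
$$\|\rho\|_{L^\infty}\le C\Big(1+\sup\int\rho|z|^4\Big)^{1/2}\le CZ.\tag{3.16}$$

**Step 2: The gradient of $w$.** Let $y=v-2z$ and $L=\partial_t+y\cdot\nabla-\Delta$. Then $\rho Lf=\rho D_tf-\operatorname{div}(\rho\nabla f)$ and
$$L\partial_kf=\partial_kLf-\partial_ky_j\,\partial_jf.$$
Multiply the last identity by $\rho\,\partial_kf$, and integrate both terms on the right by parts in $x_k$. This gives
$$
\begin{aligned}
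\frac12\frac d{dt}\int\rho|\nabla f|^2+\int\rho|\nabla^2f|^2
&=-\int Lf\,\operatorname{div}(\rho\nabla f)+\int y_j\,\partial_k(\rho\,\partial_jf\,\partial_kf)\\
&\le C\int\rho\big(|Lf|+|w||\nabla f|\big)\big(|\nabla^2f|+|w||\nabla f|\big).
\end{aligned}
$$
Consequently,
$$\frac d{dt}\int\rho|\nabla f|^2+\int\rho|\nabla^2f|^2\le C\int\rho\big(|Lf|^2+|w|^2|\nabla f|^2\big).\tag{3.17}$$
By (1.5),
$$Lv=-\nabla\theta-\theta z,\qquad Lz_i=-\partial_i\operatorname{div}v-z_j\partial_iv_j.\tag{3.18}$$
Estimates (3.15) and (3.16) show that $\iint\rho|Lv|^2\le CZ^2$. Applying (3.17) to the components of $v$, we get $\iint\rho|\nabla^2v|^2\le CZ^2$, and therefore $\iint\rho|Lz|^2\le CZ^2$. We then apply (3.17) to the components of $z$. Since $|\nabla h|\le\sqrt\rho\,(|\nabla^2w|+|w||\nabla w|)$, we conclude that
$$\sup\|h\|_2^2+\int_0^T\|h\|_6^2\,dt\le CZ^2.\tag{3.19}$$

**Step 3: The temperature.** Let $\delta=1-b\in(0,\frac12)$, and take $k=1+\delta$ in (3.1). Then $\kappa\Theta^{k-2}\ge\kappa_0$. By (3.11) and (3.4) with $\alpha=1$,
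$$Z\le C+C\iint h^2\Theta^\delta+C\iint\rho\Theta^{2+\delta}.$$
Hölder's inequality in space gives $\int h^2\Theta^\delta\le\|\Theta\|_6^\delta\|h\|_6^{\delta/2}\|h\|_2^{2-\delta/2}$. By Hölder's inequality in time, Lemma 3.4 and (3.19),
$$
\iint h^2\Theta^\delta\le\sup\|h\|_2^\delta\Big(\int_0^T\|\Theta\|_6^2\Big)^{\frac\delta2}\Big(\int_0^T\|h\|_6^2\Big)^{\frac\delta4}\Big(\iint h^2\Big)^{1-\frac{3\delta}4}\le CZ^{2\delta}.
$$
Similarly, Lemma 3.4 and (3.14) with $s=2$ give
$$\iint\rho\Theta^{2+\delta}\le\Big(\iint\rho\Theta^2\Big)^{1-2\delta}\Big(\iint\rho\Theta^{5/2}\Big)^{2\delta}\le CZ^{2\delta}.$$
Thus $Z\le CZ^{2\delta}$, and $Z\le C$ because $2\delta<1$. The proposition follows from (3.16), (3.19) and the embedding $L^\infty L^2\cap L^2L^6\subset L^{10/3}$. ∎

## 4 Lower bound of $\rho$

### 4.1 The models of Brenner and Svärd

**Proposition 4.1.** *For (B) and (S), $C^{-1}\le\rho\le C$ in $Q_T$.*

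*Proof.* In both models $\nu$ is bounded below by a positive constant. For $j=\pm k$ with $k\ge2$,
$$\frac d{dt}\int\rho^j=-j(j-1)\int\rho^{j-2}\big(\nu|\nabla\rho|^2-\rho v\cdot\nabla\rho\big).$$
Let $\phi=\rho^{\pm1}$ and $f=\phi^{k/2}$. With constants independent of $k$, we get
$$\frac d{dt}\|f\|_2^2+c\|\nabla f\|_2^2\le Ck^2\int|v|^2f^2\le Ck^2\|v\|_{3p}^2\|f\|_2^{2-\frac2p}\|f\|_6^{\frac2p}.$$
The Sobolev and Young inequalities give
$$\frac d{dt}\|f\|_2^2+c\|f\|_6^2\le Ck^3g(t)\|f\|_2^2,\qquad g=1+\|v\|_{3p}^{\frac{2p}{p-1}}.\tag{4.1}$$
By (3.6), $g$ is bounded in $L^{(p-1)/2}(0,T)$, and $(p-1)/2>1$. For $k=2$, Gronwall's inequality shows that $\iint\phi^2\le C$.

For general $k$, let $r=\frac{p-1}{p-3}$. Then
$$\int_0^Tg\|f\|_2^2\,dt\le C\big(\sup\|f\|_2^2\big)^{1-\frac1r}\Big(\iint f^2\Big)^{\frac1r}.$$
Integrating (4.1) and absorbing the supremum by Young's inequality, we obtain (2.4) with $\omega=V=s=1$. Lemma 2.3 with $k_0=2$ now bounds $\phi$. ∎

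### 4.2 Boundedness of the temperature

The next lemma applies to all three models, with $h=\sqrt\rho|\nabla w|$. It does not use a lower bound for $\rho$.

**Lemma 4.1.** *Assume that $\rho\le C$, that $\|\Theta\|_{L^2L^6}\le C$, and that both inequalities in (3.11) hold.*

*(i) If $\|h\|_{L^q}\le C$ for some $q>2$, then, with $n=3q/4$,*
$$\|\Theta\|_{L^nL^{3n}}+\iint\rho\,\Theta^{(5n-1)/3}\le C.$$

*(ii) If $\iint\rho(|\nabla w|^6+\Theta^3)\le C$, then $\Theta\le C$.*

*Proof.* (i) Let $k=n-\frac12>1$ and $I=\int\rho\Theta^k$. We use (3.1), the bound $\kappa\ge\kappa_0\Theta^{1/2}$, and (3.4) with $\alpha=2/n$. They give
$$I'+c\|\Theta\|_{3n}^n\le C+C\int h^2\Theta^{n-\frac32}+C\int\rho\Theta^{k+1}.$$
Since $(n-\frac32)\frac q{q-2}=n$, the first integral is at most $\varepsilon\|\Theta\|_{3n}^n+C_\varepsilon\|h\|_q^q$. For the second, we use $\rho\Theta^k\le C\Theta^n$ to get
$$\int\rho\Theta^{k+1}\le\|\Theta\|_6\,I^{3/4}\|\rho\Theta^k\|_3^{1/4}\le\varepsilon\|\Theta\|_{3n}^n+C_\varepsilon\|\Theta\|_6^{4/3}I.$$
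Gronwall's inequality bounds $\sup I$ and $\|\Theta\|_{L^nL^{3n}}$. Finally, $\int\rho\Theta^{n+2k/3}\le CI^{2/3}\|\Theta\|_{3n}^n$, and $n+\frac{2k}3=\frac{5n-1}3$.

(ii) We have $H\le C\rho(1+|\nabla w|^2)\Theta$. For $k\ge2$, identity (3.1) and inequality (3.4) with $\alpha=2$ give
$$\sup\int\rho\Theta^k+\int_0^T\|\Theta^{k/2}\|_6^2\,dt\le C\|\Theta(0)\|_\infty^k+Ck\iint\rho(1+|\nabla w|^2)\Theta^k,$$
with $C$ independent of $k$. By Hölder's inequality, the last integral is at most $C(\iint\rho\Theta^{3k/2})^{2/3}$. Apply Lemma 2.3 with $\omega=\rho$, $s=3/2$, $V=1$ and $k_0=2$. ∎

In the rest of this section we consider (K), and we put $B=|w|^2+\Theta$.

**Lemma 4.2.** *For $0<\alpha\le\frac12$ and $\frac52<q<\infty$,*
$$\|\rho^\alpha\nabla w\|_{L^q}\le C\Big(1+\|\rho^\alpha B\|_{L^q}+\|\rho^\alpha B^{3/2}\|_{L^{2q/3}}+\mathcal M_{7,2\alpha}^{1/2}\Big).\tag{4.2}$$

*Proof.* By (2.3),
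$$(\partial_t-\Delta)\rho^\alpha=\alpha\rho^\alpha\big((1-\alpha)|z|^2-v\cdot z-\operatorname{div}v\big).$$
Together with (3.18), this gives
$$(\partial_t-\Delta)(\rho^\alpha v)=-\nabla(\rho^\alpha\theta)+R_1,\qquad(\partial_t-\Delta)(\rho^\alpha z)=-\nabla(\rho^\alpha\operatorname{div}v)+R_2,$$
where
$$|R_i|\le C\rho^\alpha|w||\nabla w|+C\rho^\alpha B^{3/2}.$$
Split each $R_i$ into two parts according to this bound. Define $r$ by $\frac1r=\frac3{5q}+\frac15$. Both $\frac1r-\frac1q$ and $\frac3{2q}-\frac1q$ lie in $(0,\frac15)$.

We apply Lemma 2.1(iii) to the gradient terms and Lemma 2.1(i) to the remainders, first for $\rho^\alpha v$ and then for $\rho^\alpha z$. The derivatives falling on $\rho^\alpha$ contribute at most $C\rho^\alpha B$. Hence
$$\|\rho^\alpha\nabla w\|_{L^q}\le C\Big(1+\|\rho^\alpha B\|_{L^q}+\|\rho^\alpha B^{3/2}\|_{L^{2q/3}}+\big\|\rho^\alpha|w||\nabla w|\big\|_{L^r}\Big).$$
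By Hölder's inequality,
$$\big\|\rho^\alpha|w||\nabla w|\big\|_{L^r}\le\|\rho^\alpha\nabla w\|_{L^q}^{3/5}\,\big\|\rho^\alpha|w|^{5/2}\nabla w\big\|_{L^2}^{2/5}.$$
Young's inequality now gives (4.2). ∎

**Proposition 4.2.** *For (K), $\Theta\le C$. Moreover, $\iint(h^q+\rho B^q)\le C_q$ for every $1\le q<\infty$.*

*Proof.* By Proposition 3.3, the standing hypotheses of Lemma 4.1 hold, and $h$ is bounded in $L^{10/3}$.

Suppose that $h$ is bounded in $L^q$ for some $q\ge10/3$, and let $n=3q/4\ge5/2$. By Lemma 4.1(i), $\Theta$ is bounded in $L^nL^{3n}$. Hence (3.13) bounds $\mathcal M_{m,1}$ for $2\le m\le3n$, a range which contains $m=7$. Since $\frac{3n}2\le\frac{5n-1}3$, we also obtain
$$\iint\rho B^{3n/2}\le C.$$
Use (4.2) with $\alpha=\frac12$ and with $3n/2$ in place of $q$. The weights $\rho^{3n/4}$ and $\rho^{n/2}$ that occur on the right are at most $C\rho$. Therefore $h$ is bounded in $L^{3n/2}=L^{9q/8}$. Repeating this step proves the second assertion.

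Since $Q_{T^*}$ has finite measure, Hölder's inequality now bounds $\iint\rho^\alpha B^q$ for all $\alpha\in(0,1]$ and all finite $q$. In particular, (3.12) gives $\mathcal M_{7,1/3}\le C$. Taking $\alpha=\frac16$ and $q=6$ in (4.2), we find
$$\iint\rho|\nabla w|^6\le C.$$
Lemma 4.1(ii) then bounds $\Theta$. ∎

### 4.3 The logarithmic inequality

With $\rho$ and $\theta$ bounded above, we can run the argument of [16, 17].

**Proposition 4.3.** *For (K), let $V_T=\max\{1,\|\rho^{-1}\|_{L^\infty(Q_T)}\}$ and $\ell(T)=4+\log V_T$. Then*
$$\|v\|_{L^\infty(Q_T)}^2\le C\ell(T)\qquad\text{and}\qquad\ell(T)\le C.$$

*Proof.* **Step 1: The effective velocity.** Test the second equation of (1.5) with $|v|^{k-2}v$, where $k\ge4$. Since $\theta\le C$,
$$
\begin{aligned}
&\frac1k\frac d{dt}\int\rho|v|^k+\int\rho|v|^{k-2}\big(|\nabla v|^2+(k-2)|\nabla|v||^2\big)\\
&\qquad\le C\int\rho|v|^{k-2}\big(|\nabla v|+(k-2)|\nabla|v||\big).
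\end{aligned}
$$
Hence, with $C$ independent of $k$,
$$\frac d{dt}\int\rho|v|^k+\int\rho\big|\nabla|v|^{k/2}\big|^2\le Ck^2\int\rho|v|^{k-2}\le Ck^2\Big(\int\rho|v|^k\Big)^{1-\frac2k}.\tag{4.3}$$
It follows that $\frac d{dt}(1+\int\rho|v|^k)^{2/k}\le Ck$, and so
$$\Big(\iint\rho|v|^k\Big)^{1/k}\le C\sqrt k.\tag{4.4}$$
By (3.4),
$$\|f\|_6^2\le CV_T\int\rho|\nabla f|^2+C\int\rho f^2.$$
Integrating (4.3) and using $|v|^{k-2}\le1+|v|^k$, we obtain (2.4) with $\phi=|v|$, $\omega=\rho$, $s=1$ and $V=V_T$. Choose $k_0=\ell(T)$, so that $V_T^{C/k_0}\le e^C$. Lemma 2.3 and (4.4) give the first inequality.

**Step 2: The density.** By (2.3), the function $\tau=-\log\rho$ satisfies
$$\tau_t-\Delta\tau=\operatorname{div}v+v\cdot z-|z|^2\le\operatorname{div}v+\tfrac14|v|^2.$$
The heat semigroup preserves positivity. Duhamel's formula, Lemma 2.1(i) and Step 1 therefore give
$$\ell(T)\le C+C\sqrt{\ell(T)}+C\int_0^T\ell(t)\,dt.$$
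We absorb the square root and apply Gronwall's inequality. ∎

## 5 High-order estimates

We now know that $C^{-1}\le\rho\le C$ in all three models.

**Proposition 5.1.** *In all three models, $\theta$ is bounded and $\rho$ is uniformly Hölder continuous on $Q_{T^*}$. The functions $w$, $\nabla w$ and $\nabla\rho$ belong to $L^q(Q_{T^*})$ for every finite $q$.*

*Proof.* For (K), this follows from Propositions 4.2 and 4.3, and from Lemma 2.1(ii) applied to the first equation of (1.5).

Consider (B) and (S), and let $B=|v|^2+\Theta$. By (3.2), (3.6) and interpolation, $v$ is bounded in $L^{5p/3}$ and $\Theta$ is bounded in $L^{\beta+2/3}$. Thus $B$ is bounded in $L^{q_0}$ for some $q_0>5/2$. Lemma 2.1(ii), applied to
$$\rho_t-\operatorname{div}(\nu(\rho)\nabla\rho)=-\operatorname{div}(\rho v),\tag{5.1}$$
gives the Hölder bound for $\rho$.

Suppose that $B$ is bounded in $L^q$ for some $q\ge q_0$. By (5.1) and Lemma 2.1(iii), $\nabla\rho$ is bounded in $L^{2q}$. Write $\operatorname{div}\mathbb S=\operatorname{div}(\mathbb A\nabla v)$, where
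$$\mathbb A\xi=\mu\xi+(\mu+\lambda)(\operatorname{tr}\xi)\mathbb I\quad\text{for (B)},\qquad\mathbb A\xi=\rho\nu\xi\quad\text{for (S)}.$$
The momentum $J=\rho v$ solves
$$J_t-\operatorname{div}(\rho^{-1}\mathbb A\nabla J)=-\operatorname{div}\big(\rho v\otimes u+\rho\theta\,\mathbb I+\rho^{-1}\mathbb A(v\otimes\nabla\rho)\big).$$
The tensor on the right is bounded by $C(B+|\nabla\rho|^2)$. Lemma 2.1(iii) therefore bounds $\nabla J$, and hence $\nabla v$, in $L^q$.

In particular, $J_t-\Delta J$ is the divergence of a tensor bounded in $L^q$. By Lemma 2.1(i), $v$ is bounded in $L^s$ whenever $\frac1s>\frac1q-\frac15$. The two-sided density bound implies (3.11), so Lemma 4.1(i) bounds $\Theta$ in $L^{5q/4-1/3}$.

Since $q_0>5/2$, we can fix $\chi\in(1,\frac{11}{10})$ with $\frac1{2\chi}>1-\frac{q_0}5$. For every $q\ge q_0$ we then have
$$\frac1{2\chi q}>\frac1q-\frac15,\qquad\chi q\le\frac{5q}4-\frac13.$$
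Thus $B$ is bounded in $L^{\chi q}$. Repeating the argument gives all finite exponents, and Lemma 4.1(ii) bounds $\theta$. ∎

**Proposition 5.2.** *In all three models, $U\in W^{2,1}_6(Q_{T^*})$.*

*Proof.* The pressure $P=\rho\theta$ is bounded and satisfies
$$c_vP_t-\operatorname{div}\Big(\frac\kappa\rho\nabla P\Big)=H-\operatorname{div}\Big(c_vPu+\frac{\kappa\theta}\rho\nabla\rho\Big),$$
with periodic or no-flux conditions. The pair $(\rho,\theta)$ stays in a compact subset of $(0,\infty)\times[0,\infty)$, so $\kappa/\rho$ is bounded above and below. By Proposition 5.1, both $H$ and the vector field on the right belong to every $L^q$, $q<\infty$.

Lemma 2.1(ii) shows that $P$ is uniformly Hölder continuous. The same is then true of $\theta$ and $\kappa/\rho$. By Lemma 2.1(iii), $\nabla P$, and hence $\nabla\theta$, belongs to every $L^q$, $q<\infty$.

In (2.2), the term $G$ is a polynomial in $w$ and $\nabla U$ whose coefficients are smooth functions of $(\rho,\theta)$. Hence $G\in L^6(Q_{T^*})$. The principal coefficients are uniformly continuous and nondegenerate. We apply Lemma 2.1(iv) to each equation, treating $v$ before $z$ in the case (K). ∎

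## 6 Proof of Theorems 1.1 and 1.2

Assume first that (1.3) holds, and let $U$ be the maximal solution of Lemma 2.2. Suppose that $T^*<\infty$. Propositions 4.1 and 4.3 give $\inf_{Q_{T^*}}\rho>0$, and Proposition 5.2 gives $U\in W^{2,1}_6(Q_{T^*})$. This contradicts Lemma 2.2, so $T^*=\infty$.

Uniqueness and smoothness are contained in the same lemma. The two-sided bounds hold because $\rho$ and $\theta$ are continuous and positive on each $\overline{Q_T}$. This proves Theorem 1.1, and it proves Theorem 1.2 under (1.3).

It remains to allow $\kappa$ to degenerate at $\theta=0$ in (K). We have
$$2|\mathcal D(u)|^2-\theta\operatorname{div}u\ge\tfrac23(\operatorname{div}u)^2-\theta\operatorname{div}u\ge-\tfrac38\theta^2.$$
By the minimum principle, every positive solution satisfies
$$\theta(t,x)\ge\underline\theta(t):=\Big(\frac1{\min\theta_0}+\frac{3t}{8c_v}\Big)^{-1},\tag{6.1}$$
whatever the conductivity is.

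Fix $T<\infty$. Choose a smooth function $0\le\zeta\le1$ which vanishes near $0$ and equals $1$ on $[\underline\theta(T)/2,\infty)$. The conductivity
$$\tilde\kappa=\zeta(\theta)\kappa+1-\zeta(\theta)$$
satisfies (1.3), possibly with a smaller $\kappa_0$. By (6.1), the systems with conductivities $\kappa$ and $\tilde\kappa$ have the same solutions on $[0,T]$ for the given data. Since $T$ is arbitrary, Theorem 1.2 follows. ∎
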